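\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Pcut}{P_{\mathrm{cut}}}
\newcommand{\eps}{\varepsilon}

\title{A $(10/3+\eps)$-approximation for Subset Feedback Vertex Set\\ via laminar cuts and an extreme point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Subset Feedback Vertex Set problem (SFVS): given an undirected graph with non-negative vertex costs and a set of terminals, delete a cheapest set of vertices so that no terminal lies on a cycle. The best published approximation ratio is $8$, due to Even, Naor, and Zosin (2000), and no ratio below $2$ is possible under UGC. We give a deterministic polynomial-time $(10/3+\eps)$-approximation. The algorithm solves an LP over cuts whose value is at most twice the optimum, and obtains an optimal solution supported on a laminar family. This reduces SFVS to a rounding problem on a tree, which we solve with a loss of $5/3+\eps$. The rounding combines an extreme point property, an explicit construction at vertices of degree three, and a counting argument showing that one of the two always applies.
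\end{abstract}

\section{Introduction}
In the \emph{Subset Feedback Vertex Set} problem (SFVS) we are given an undirected graph $G=(V,E)$, costs $c:V\to\mathbb{Q}_{\ge0}$, and terminals $S\subseteq V$. A set $X\subseteq V$ is \emph{feasible} if no cycle of $G-X$ contains a terminal. We seek a feasible set of minimum cost, and write $\OPT$ for this cost. The problem generalizes Feedback Vertex Set (FVS) and Node Multiway Cut. Both have $2$-approximations \cite{BBF,BG,GVY}, obtained by quite different methods. Since SFVS also generalizes Vertex Cover, it has no $(2-\eps)$-approximation under the Unique Games Conjecture \cite{KR}. A recent preprint \cite{OpenAI} obtains this bound for Vertex Cover assuming only $\mathrm{P}\ne\mathrm{NP}$.

Even, Naor, and Zosin \cite{ENZ} gave an $8$-approximation for SFVS, and to our knowledge no better ratio has been published. Chekuri and Madan \cite{CM} found a compact LP with integrality gap at most $13$. The gap between $2$ and $8$ is a stated motivation for the polyhedral work on FVS in \cite{CCFKW,CCK}. In particular, Chandrasekaran, Chekuri, and Kulkarni \cite{CCK} proved an extreme point property for FVS that had been conjectured as a step towards SFVS, and they list the approximability of SFVS as open. In this paper we lower the ratio to $10/3+\eps$.

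We need some notation to describe our LP. Call an edge of $G$ \emph{special} if it is incident to a terminal, and let $R$ be the set of special edges. We form a set $N$ of \emph{ports}. An edge that is not special has one port, which belongs to both of its endpoints. A special edge has two ports, one belonging to each endpoint. Let $N(v)$ be the set of ports that belong to $v$. For $U\subseteq N$, let $\delta(U)\in\mathbb{F}_2^R$ be the indicator vector of the special edges with exactly one port in $U$.

\begin{definition}[Cut Polyhedron]
The polyhedron $\Pcut$ has variables $x_v\ge0$ for $v\in V$ and $y_U\ge0$ for $\emptyset\ne U\subseteq N$, and the constraints
\begin{align}
\sum_{U:\,|U\cap\{a,b\}|=1}y_U&\le x_v &&\text{for all $v\in V$ and distinct $a,b\in N(v)$},\label{eq:sep}\\
\sum_{U\ni a}y_U&\le1&&\text{for all }a\in N,\label{eq:depth}\\
\sum_{U:\,\delta(U)\notin W}y_U&\ge|R|-\dim W&&\text{for all subspaces }W\subseteq\mathbb{F}_2^R.\label{eq:span}
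\end{align}
We write $\LP:=\min\{c^Tx:(x,y)\in\Pcut\}$.
\end{definition}

Deleting a feasible set $X$ splits the ports into parts on which the special edges form a forest. The intended solution has $y_U=1$ on these parts, and $x$ is \emph{twice} the indicator vector of $X$. Thus $\LP\le2\OPT$ (Lemma~\ref{lem:valid}).

For a graph $F$, let $\cyc(F)$ be the dimension of its cycle space, that is, the number of edges minus the number of vertices plus the number of components. We prove two theorems. The first is derived from the second.

\begin{theorem}[Approximation for SFVS]\label{thm:main}
For every $\eps>0$, one can deterministically find a feasible set of cost at most $(5/3+\eps/2)\LP\le(10/3+\eps)\OPT$ in time polynomial in the input size and $1/\eps$.
\end{theorem}

\begin{theorem}[Rounding on a Tree]\label{thm:tree}
Let $T$ be a rooted tree with rational edge lengths $y\ge0$ in which every vertex is within distance $1$ of the root. Let $\Gamma$ be a multigraph obtained from $T$ by adding \emph{special} edges of length $0$, and suppose that $y(F)\ge\cyc(F)$ for every subgraph $F$ of $\Gamma$. For every $\eps>0$ there is a random set $C\subseteq E(T)$ such that $\Gamma-C$ is always a forest and
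\[
\Pr[C\cap E(T')\ne\emptyset]\le(5/3+\eps)\,\diam_y(T')\qquad\text{for every subtree $T'$ of $T$}.
\]
The distribution of $C$ can be listed deterministically in time polynomial in the input size and $1/\eps$.
\end{theorem}

\paragraph{Distance from the Lower Bound.}
We do not reach the ratio $2$, so the approximability of SFVS remains open. Our reduction does isolate a question that would settle it. If Theorem~\ref{thm:tree} holds with $1$ in place of $5/3$, then SFVS has a $(2+\eps)$-approximation.

\subsection{Technical Overview and AI Disclosure}
We first show that the LP has an optimal solution with laminar support, and that such a solution can be found efficiently. The laminar family is the tree $T$. The ports of a vertex $v$ span a subtree of diameter at most $x_v$, and we delete $v$ if this subtree loses an edge.

By matroid theory, there is a random set $C$ that breaks all cycles of $\Gamma$ and contains each edge $e$ with probability at most $y(e)$. This bounds the probability of hitting a subtree by its total length, which can be far larger than its diameter. So the cuts on different branches must be positively correlated. We enforce this with a random $1$-Lipschitz function on $T$ whose value at each point is essentially uniform, and we cut at its zeros. The diameter bound is then automatic, and the task is to put a zero on every cycle.

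We construct this function by induction, using two reductions. The first removes a set of paths that is long enough in total. It uses iterative rounding, where the variables are the probability distributions already constructed for the remaining components. This reduction wastes some length on paths that contain no special edge, because the function must be interpolated along them. The second reduction removes a vertex of degree three and wastes nothing. After scaling the lengths by $5/3$, a counting argument shows that one of the two always applies. This is the step that uses constraint~\eqref{eq:depth}.

\paragraph{Declaration.} This paper, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

\subsection{Related Work}
FVS has $2$-approximations by local ratio \cite{BBF,BG}, by the primal-dual method \cite{CGHW}, and by iterative rounding \cite{CCK}. The edge version of SFVS has a $2$-approximation due to Even, Naor, Schieber, and Zosin \cite{ENSZ}.

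We borrow several ideas. Our LP loses its factor $2$ by charging each deleted vertex to two parts, and is solved with Gomory--Hu trees \cite{GH}. Both features appear in algorithms for edge cuts, such as the Steiner $k$-cut algorithm of Chekuri, Guha, and Naor \cite{CGN}. Our uncrossing and rank arguments follow Jain \cite{Jain}; see also \cite{LRS}. Lemma~\ref{lem:extreme} is modeled on the threshold $1/2$ of \cite{CCK}, although it concerns a different polyhedron and does not use their theorem. Cutting at a uniformly random level of a Lipschitz function is a standard device for multiway cut; see, for example, \cite{CKR}. We also use standard facts on matroid polyhedra and submodular minimization \cite{Schrijver} and on the ellipsoid method \cite{GLS}.

\paragraph{Organization.} Section~\ref{sec:laminar} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:tree}. Section~\ref{sec:labels} introduces the random labelings. Sections~\ref{sec:extreme} and~\ref{sec:three} give the two reductions, and Section~\ref{sec:count} gives the counting argument. Section~\ref{sec:alg} completes the proof of Theorem~\ref{thm:tree}.

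\section{Laminar Solutions of the Cut Polyhedron}\label{sec:laminar}
For $X\subseteq V$, consider the finest partition of $N$ in which each set $N(v)$ with $v\notin X$ lies within one class. We call its classes the \emph{$X$-parts}. Each special edge joins the two parts, possibly equal, that contain its ports.

\begin{lemma}[Validity]\label{lem:valid}
A set $X$ is feasible if and only if the special edges form a forest on the $X$-parts. Moreover, $\LP\le2\OPT$.
\end{lemma}
\begin{proof}
A cycle of $G$ contains a terminal if and only if it contains a special edge. Each $X$-part is either the set of ports of a component of $(G-X)-R$, or a single port that belongs only to vertices of $X$. A special edge with an endpoint in $X$ is pendant at a part of the second kind. The other special edges contain a cycle on the parts exactly when $G-X$ has a cycle through a special edge. This proves the first claim.

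For feasible $X$, set $y_U=1$ on the $X$-parts, $x_v=2$ on $X$, and all other variables to $0$. Constraints \eqref{eq:sep} and \eqref{eq:depth} hold. The vectors $\delta(U)$ of the parts are the rows of the incidence matrix of a forest, so they span $\mathbb{F}_2^R$. Hence at least $|R|-\dim W$ of them lie outside any subspace $W$.
\end{proof}

\subsection{Uncrossing}
Two sets $A,B\subseteq N$ \emph{cross} if $A\cap B$, $A\setminus B$, and $B\setminus A$ are all non-empty.

\begin{lemma}[Uncrossing]\label{lem:uncross}
Let $(x,y)\in\Pcut$, and let $A,B$ be crossing sets in the support of $y$. For small $\eta>0$, we can subtract $\eta$ from $y_A$ and $y_B$, and add $\eta$ either to $y_{A\cap B}$ and $y_{A\cup B}$ or to $y_{A\setminus B}$ and $y_{B\setminus A}$, without leaving $\Pcut$.
\end{lemma}
\begin{proof}
Neither option increases the left side of \eqref{eq:sep} or \eqref{eq:depth}. Call a subspace \emph{tight} if \eqref{eq:span} holds with equality for it. For subspaces $W,W'$ and any vector $z$,
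\[
1[z\notin W]+1[z\notin W']\ge1[z\notin W+W']+1[z\notin W\cap W'],
\]
with strict inequality if $z\in W+W'$ and $z\notin W\cup W'$. Dimension is modular. So if $W$ and $W'$ are tight, no set $U$ in the support of $y$ has $\delta(U)\in(W+W')\setminus(W\cup W')$.

In each option the two new vectors sum to $\delta(A)+\delta(B)$. Hence an option can decrease the left side of \eqref{eq:span} for $W$ only if $\delta(A),\delta(B)\notin W$ and one of the new vectors lies in $W$. Suppose the first option does this for a tight $W$, and the second for a tight $W'$. Then $W$ contains $\delta(A\cap B)$ or $\delta(A\cup B)$, and $W'$ contains $\delta(A\setminus B)$ or $\delta(B\setminus A)$. In all four cases the sum of the two vectors is $\delta(A)$ or $\delta(B)$. This sum lies in $W+W'$ but not in $W\cup W'$, a contradiction.
\end{proof}

\begin{lemma}[Laminar Optimum]\label{lem:laminar}
An optimal solution of the LP with laminar support can be found in polynomial time.
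\end{lemma}
\begin{proof}
Among all optimal solutions, we minimize $\Phi(y):=\sum_Uy_U\,|U|\,(|N|+1-|U|)$. The coefficient of $y_U$ is the cut function of the complete graph on $N\cup\{r\}$, where $r$ is a new element. Both options in Lemma~\ref{lem:uncross} strictly decrease $\Phi$, so the minimizer has laminar support.

It remains to solve the two LPs. A \emph{basis} is a family of $|R|$ sets whose vectors $\delta(U)$ are linearly independent. By Edmonds' theorem on matroid polyhedra, $y\ge0$ satisfies \eqref{eq:span} if and only if it dominates a convex combination of incidence vectors of bases. We may assume that $y$ equals such a combination. Each LP then has polynomially many rows, and a column for every basis. Separating over its dual amounts to finding a basis of minimum weight, where the weight of $U$ is the capacity of the cut $U$ in a graph on $N\cup\{r\}$ with non-negative capacities.

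Compute a Gomory--Hu tree of this graph, and represent each of its cuts by the side that avoids $r$. A set $U\subseteq N$ is the symmetric difference of the cuts of the Gomory--Hu edges that leave $U$. Each of these cuts is a minimum cut between two elements separated by $U$, so it weighs no more than $U$. Since $\delta$ is linear, the matroid greedy algorithm restricted to the Gomory--Hu cuts finds a basis of minimum weight. The ellipsoid method now gives optimal primal solutions of polynomial support \cite[Chapter~6]{GLS}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:tree}]
Let $(x,y)$ be the solution from Lemma~\ref{lem:laminar}. Let $T$ be the tree of its laminar support, with an additional root. The edge from a set $U$ to its parent has length $y_U$. Place each port at the smallest set containing it, or at the root if there is none. Let $\Gamma$ consist of $T$ and the special edges, each joining the locations of its two ports. By \eqref{eq:depth}, every vertex of $T$ is within distance $1$ of the root.

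Let $F$ be a subgraph of $\Gamma$. Since $T$ is acyclic, the cycle space of $F$ projects injectively to $\mathbb{F}_2^R$. Let $W$ be the orthogonal complement of the image, so that $|R|-\dim W=\cyc(F)$. If $\delta(U)\notin W$, then some cycle of $F$ has an odd number of special edges across $U$, and so it uses the tree edge of $U$. Thus \eqref{eq:span} gives $y(F)\ge\cyc(F)$.

Apply Theorem~\ref{thm:tree} with $\eps/2$. For $v\in V$, let $T_v$ be the subtree spanned by the locations of $N(v)$. By \eqref{eq:sep}, $\diam_y(T_v)\le x_v$. Let $X:=\{v:C\cap E(T_v)\ne\emptyset\}$. Every $X$-part is placed within one component of $T-C$. The special edges form a forest on these components, and hence also on the $X$-parts. So $X$ is feasible, and its expected cost is at most $(5/3+\eps/2)\LP$. We output the cheapest $X$ in the support of the distribution.
\end{proof}

\section{Stationary Labelings}\label{sec:labels}
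From now on, $T$ and $\Gamma$ are as in Theorem~\ref{thm:tree}. Note that $\Gamma$ has no loops. In Sections~\ref{sec:labels}--\ref{sec:three} we fix an even integer $k=2m$ and non-negative integer lengths $\ell$ on the tree edges. They will be chosen in Section~\ref{sec:alg}.

\paragraph{Notation.}
Subdivide each tree edge $e$ into $\ell(e)$ unit \emph{segments}. The vertices of $\Gamma$ and the ends of segments are \emph{joints}. Each segment also has a \emph{midpoint}, which is a \emph{neighbor} of its two ends. Joints and midpoints are \emph{points}. The distance $d$ between points is measured along tree edges in half segments. Thus the $i$th midpoint of a path is at distance $2i-1$ from its start.

All probability spaces are finite, and we freely refine them by splitting outcomes. The \emph{mass} of an event is $k$ times its probability. We write $a_+:=\max\{a,0\}$.

\begin{definition}[Stationary and Good Labelings]
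A \emph{labeling} of a subgraph $H\subseteq\Gamma$ gives each point $x$ of $H$ a label $g(x)\in\{0,\dots,k\}$. Joints have odd labels, midpoints have even labels, and the labels of neighbors differ by $1$. The ends of a tree edge of length $0$ have equal labels. Special edges impose no condition.

A random labeling is \emph{stationary} if the event $g(x)\le j$ has mass $j+1$, for every point $x$ and every $0\le j<k$ of the parity required at $x$. It is \emph{good} if it is stationary and, in every outcome, every cycle of $H$ contains a midpoint with label $0$.
\end{definition}

In particular, a stationary label at a joint takes each of the values $1,3,\dots,k-1$ with mass $2$.

\begin{lemma}[Hitting Subtrees]\label{lem:hit}
In a stationary labeling of $\Gamma$, a subtree $T'$ of $T$ contains a label $0$ with probability at most $\diam_\ell(T')/k$.
\end{lemma}
\begin{proof}
Let $D:=\diam_\ell(T')$. We may assume $1\le D\le k$. Let $x$ be the center of $T'$. It is a joint if $D$ is even and a midpoint if $D$ is odd. Every midpoint of $T'$ is within distance $D-1$ of $x$. So a label $0$ in $T'$ forces $g(x)\le D-1$, an event of mass $D$.
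\end{proof}

The next two lemmas construct labelings of paths. In both, we identify the ends of edges of length $0$.

\begin{lemma}[Filling a Path]\label{lem:fill}
Let $Q$ be a path of segments, possibly a single point. Let $\bar g$ be a random $1$-Lipschitz function on its points, whose values are $\infty$ or non-negative integers of the required parity. Suppose that $\bar g(x)\le j$ has mass at most $j+1$ for all $x$ and all $0\le j<k$ of the parity of $x$. Then $Q$ has a stationary labeling $g\le\bar g$.
\end{lemma}
\begin{proof}
We define events $E(x,j)$, for $j$ of the parity of $x$, by downward induction on $j$. For $j\ge k-1$, let $E(x,j)$ be the whole space. For $j\le k-2$, we choose an event $E(x,j)$ of mass $j+1$ with
\[
\{\bar g(x)\le j\}\ \subseteq\ E(x,j)\ \subseteq\ E(x,j+2)\cap\bigcap_{x'\text{ a neighbor of }x}E(x',j+1).
\]
The left side is contained in the right side because $\bar g$ is $1$-Lipschitz. There are at most two events $E(x',j+1)$. Each has mass $j+2$ and lies in $E(x,j+2)$, which has mass at most $j+3$. So the right side has mass at least $j+1$, and the choice is possible. Let $g(x)$ be the least $j$ for which $E(x,j)$ occurs.
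\end{proof}

If $\bar g(x)$ is bounded above by a given stationary label, then $g(x)$ equals that label, since the two have the same distribution.

\begin{lemma}[Extension]\label{lem:extend}
Let $Q$ be a path of $L$ segments. Suppose that none, one, or both of its ends carry stationary labels, and that $L\ge m$ if both do. Suppose that in each outcome at most one midpoint $z$ of $Q$ is \emph{chosen}, such that
\begin{enumerate}
\item each midpoint is chosen with mass at most $1$, and
\item $g(p)\le d(p,z)$ for each labeled end $p$.
\end{enumerate}
Then the labels extend to a stationary labeling of $Q$ in which the chosen midpoint has label $0$.
\end{lemma}
\begin{proof}
Let $\bar g(x)$ be the minimum of $d(x,z)$ and of $g(p)+d(p,x)$ over the labeled ends $p$, omitting terms that are undefined. We verify the hypothesis of Lemma~\ref{lem:fill} for $x$ and $j<k$. Say that a labeled end $p$ is \emph{in reach} if $d(p,x)<j$.

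If no end is in reach, then $\bar g(x)\le j$ requires $z$ to be one of the at most $j+1$ midpoints within distance $j$ of $x$.

Suppose that exactly one end $p$ is in reach, and let $t:=d(p,x)$. The event $g(p)\le j-t$ has mass $j-t+1$. By condition~2, it includes all outcomes with $d(p,z)\le j-t$. In any other outcome with $\bar g(x)\le j$, we have $j-t<d(p,z)\le j+t$. There are at most $t$ such midpoints, so the total mass is at most $j+1$.

Suppose that both ends are in reach, at distances $t+t'=2L$. The two ends account for mass at most $(j-t+1)+(j-t'+1)$. The midpoints not covered by either end number $2L-j-1$, which is non-negative since $j<k\le2L$. The total is again at most $j+1$.
\end{proof}

\section{Extreme Point Property and Removal of Chains}\label{sec:extreme}
\paragraph{Notation.}
Let $H$ be a $2$-connected subgraph of $\Gamma$ that is not a cycle or a single edge. Its \emph{branch vertices} are those of degree at least $3$. They divide $H$ into paths, which we call \emph{chains}. A chain is \emph{broken} if it contains a special edge, and \emph{unbroken} otherwise. The \emph{usable length} of a chain $Q$ is
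\[
u(Q):=\begin{cases}\ell(Q)&\text{if $Q$ is broken},\\ \min\{\ell(Q),(2\ell(Q)-k)_+\}&\text{if $Q$ is unbroken.}\end{cases}
\]
For a set $P$ of chains, $H-P$ is obtained by deleting their edges and internal vertices. Let $\rho(P):=\cyc(H)-\cyc(H-P)$. This is the rank function of a cographic matroid, and $\rho(\{Q\})=1$ for every chain $Q$.

\begin{lemma}[Removing Chains]\label{lem:chains}
Let $P$ be an inclusionwise minimal non-empty set of chains with $u(P)\ge k\rho(P)$. If every component of $H-P$ has a good labeling, then so does $H$.
\end{lemma}

We describe a polyhedron, prove its extreme point property, and then prove the lemma.

\subsection{The Polyhedron}
By minimality, every chain in $P$ has positive usable length. In particular, the unbroken chains in $P$ have more than $m$ segments. Let $J$ be the multigraph, possibly with loops, whose vertices are the components of $H-P$ and whose edges are the chains in $P$. For $F\subseteq P$, minimality also gives
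\begin{equation}\label{eq:usable}
u(F)=u(P)-u(P\setminus F)\ge k\big(\rho(P)-\rho(P\setminus F)\big)=k\,\cyc_J(F),
\end{equation}
where $\cyc_J(F)$ is the cycle rank of the edge set $F$ in $J$.

Number the segments of a chain $1,2,\dots$ from either end. All segments of a broken chain are \emph{usable}. A segment of an unbroken chain is usable if its number from at least one end exceeds $m$. So $Q$ has exactly $u(Q)$ usable segments. Initially, a usable segment is \emph{tied} to an end $p$ of its chain if its number from $p$ is at most $m$ and no special edge lies between it and $p$. It is tied to at most one end. Usable segments that are not tied are \emph{free}. Later, some tied segments will be made free.

Let $\Omega_z$ be the set of outcomes of the given labeling of the component $z$. For a given set $\tau$ of tied segments, define a polyhedron $\mathcal{P}_\tau$ as follows. Its variables are a probability distribution $\pi_z$ on $\Omega_z$ for each $z$, and a value $w_e\ge0$ for each usable segment $e$. Its constraints are
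\begin{align}
w_e&=\tfrac12\,\pi_z\big(g(p)=2i-1\big)&&\text{if $e$ is tied to the end $p\in z$ and has number $i$ from $p$},\notag\\
w(F)&\ge\cyc_J(F)&&\text{for all }F\subseteq P.\label{eq:cover}
\end{align}
Here $w(F)$ is the sum over the usable segments of the chains in $F$. By \eqref{eq:usable}, the given distributions together with $w\equiv1/k$ form a point of $\mathcal{P}_\tau$. The \emph{load} of a chain end is the total value of the segments of that chain tied to it. It is at most $1/2$.

\begin{lemma}[Extreme Point Property]\label{lem:extreme}
Let $(\pi,w)$ be an extreme point of $\mathcal{P}_\tau$ in which every load is less than $1/2$. Then every $\pi_z$ is a point mass, $w$ is a $0/1$ vector, and the chains with positive value meet every cycle of $J$.
\end{lemma}
\begin{proof}
Call $z$ \emph{fractional} if $\pi_z$ is not a point mass. At a component that is not fractional, each load is $0$ or $1/2$, and therefore $0$. Suppose for contradiction that there are $\nu\ge1$ fractional components.

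Since $\cyc_J$ is supermodular, the sets $F$ that are tight in \eqref{eq:cover} are closed under union and intersection. Take a maximal nested sequence $\emptyset=F_0\subset\dots\subset F_s$ of tight sets. As usual, their incidence vectors span those of all tight sets. Call the sets $F_i\setminus F_{i-1}$ \emph{layers}. A layer is \emph{pure} if its total value is positive but all its free segments have value $0$.

We claim that there are at most $\nu-1$ pure layers. Call a component of $(V(J),F_i)$ \emph{active} if it contains a fractional vertex of $J$. As $i$ grows, the number of active components starts at $\nu$, never increases, and stays positive. Let $F_i\setminus F_{i-1}$ be pure. Then $\cyc_J(F_i)>\cyc_J(F_{i-1})$, so the layer contains a cycle $Z$ of $J/F_{i-1}$. Constraint \eqref{eq:cover} for $F_{i-1}\cup Z$ gives $w(Z)\ge1$. All of this value comes from loads at active components. The cycle $Z$ has exactly two chain ends at each component that it visits, and each load is less than $1/2$. So $Z$ visits at least two active components, and these merge in step $i$. This proves the claim.

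For each fractional $z$, allow $\pi_z$ to vary by moving probability between two outcomes in its support. This gives $\nu$ parameters. Preserving the values of the pure layers imposes at most $\nu-1$ homogeneous equations, so there is a non-zero solution. Layers of value $0$ are unaffected. In every other layer, we preserve the value by adjusting a free segment of positive value. We can move slightly in this direction and in its opposite, so $(\pi,w)$ is not extreme.

Hence no component is fractional, and all tied segments have value $0$. Then $w$ is an extreme point of a face of $\{w\ge0:w\text{ satisfies \eqref{eq:cover}}\}$. This polyhedron is the dominant of the base polytope of a cographic matroid with parallel copies of its elements. So $w$ is the incidence vector of a base.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:chains}}
\begin{proof}
Start with the point given by \eqref{eq:usable}, and repeat the following.
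\begin{enumerate}
\item Replace the current point by a random extreme point of $\mathcal{P}_\tau$, so that the expectation of $\pi$ is preserved and that of $w$ does not increase. This is possible because the recession directions of $\mathcal{P}_\tau$ only increase the values of free segments.
\item If every load is less than $1/2$, stop. Otherwise take a chain end $p$ of load $1/2$. Among the segments of positive value tied to this end, make the one with the largest number free.
\end{enumerate}
Suppose that step 2 frees the segment with number $i$. Since the load was $1/2$, every outcome in the current support has $g(p)\le2i-1$. This remains true, because supports only shrink.

Each round but the last frees a segment, so the process stops. By Lemma~\ref{lem:extreme}, it ends with one outcome for each component and a set of free segments that meets every cycle of $J$. Choose the midpoint of one such segment on each chain that has any.

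We have obtained a coupling of the given labelings in which each midpoint is chosen with probability at most $1/k$. A chosen midpoint $z$ satisfies $g(p)\le d(p,z)$ for each end $p$ that is joined to it by tree edges of its chain. Indeed, either its segment was once tied to $p$, or $d(p,z)>k$. Now apply Lemma~\ref{lem:extend} to each maximal path of tree edges in each chain of $P$. Such a path has two labeled ends only if it is an unbroken chain, and then it has more than $m$ segments.

The labeling is stationary. After deleting the midpoints with label $0$, each component of $H-P$ is a forest, and the surviving chains form a forest in $J$. So the labeling is good.
\end{proof}

\section{Removal of a Vertex of Degree Three}\label{sec:three}
Lemma~\ref{lem:chains} makes no use of unbroken chains with at most $m$ segments. The next reduction uses all chains in full.

\begin{lemma}[Three Chains]\label{lem:three}
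Let $v$ have degree $3$ in $H$. Suppose that its three chains each have length less than $k$, and that their total length is at least $2k$. If the graph obtained by deleting $v$ and these chains has a good labeling, then so does $H$.
\end{lemma}
\begin{proof}
It suffices to extend the labeling so that, in every outcome, two of the three chains contain a label $0$. We treat the special edges on these chains as tree edges of length $0$, which only adds constraints. By labeling initial parts of the chains from their far ends with Lemma~\ref{lem:extend}, we may assume that the total length is exactly $2k$.

Name the chains $Q_0,Q_1,Q_2$ in order of non-decreasing length, and let $p_0,p_1,p_2$ be their far ends. Their lengths are $q$, $k-q_1$, and $k-q_2$, where $q=q_1+q_2$ and $1\le q_2\le q_1\le m$. Put
\[
A:=m-q_1,\qquad B:=m-q_2,\qquad M(\theta):=(\theta-A)_++(\theta-B)_+.
\]
\emph{Slot} $s$ of a chain is its $s$th midpoint counted from $v$. Let $t_i:=(g(p_i)+1)/2$, which is uniform on $\{1,\dots,m\}$. The \emph{natural slot} of $Q_i$ is $n_i:=\ell(Q_i)+1-t_i$. Slot $s$ of $Q_i$ satisfies condition~2 of Lemma~\ref{lem:extend} at $p_i$ exactly when $s\le n_i$. Here $n_1$ is uniform on the integers in $(A,A+m]$, and $n_2$ is uniform on those in $(B,B+m]$.

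Let $\xi\in\{0,1\}$ be an independent fair coin. Each event $\{\xi=a,\ t_i=t\}$ has mass $1$. In both cases below we choose slots on two of the chains, and a slot chosen on $Q_i$ is at most $n_i$. For each given outcome and each $i\in\{1,2\}$, the natural slot $n_i$ is chosen for exactly one value of $\xi$. So, for $\theta\le m$, the natural slots of $Q_1$ and $Q_2$ that are at most $\theta$ are chosen with total mass $M(\theta)$.

\medskip\noindent\textbf{Case 1: $q\ge m$.}
Here $A+B=k-q\le m$. An outcome has \emph{type I} if $t_0>q-m$, and \emph{type II} otherwise. We choose slots as follows.
\begin{itemize}
\item Type I, $\xi=1$. Choose $n_1$ on $Q_1$ and $n_2$ on $Q_2$.
\item Type I, $\xi=0$. Let $\sigma:=m+1-t_0\in[1,A+B]$. Choose $\sigma$ on $Q_0$. Also choose $\sigma$ on $Q_2$ if $\sigma\le B$, and $\sigma-B$ on $Q_1$ otherwise.
\item Type II, $\xi=1$. Choose $n_0$ on $Q_0$; note that $n_0>m$. Also choose the larger of $n_1,n_2$ on its chain, taking $n_2$ in case of a tie.
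\item Type II, $\xi=0$. Choose the other one of $n_1,n_2$ on its chain. These outcomes have total mass $q-m=m-A-B$. Distribute them over the slots $A+B+1,\dots,m$ of $Q_0$, with mass $1$ per slot, in increasing order of $\min\{n_1,n_2\}$.
\end{itemize}
Every slot is chosen with mass at most $1$. Let $\beta$ be the smaller of the two chosen slot numbers. We claim that $\beta\le\theta$ has mass at most $2\theta$ for all $1\le\theta\le m$.

Let $\theta\le A+B$. The outcomes of type I with $\xi=0$ contribute $\theta+\min\{\theta,A\}-(\theta-B)_+$. Any other outcome with $\beta\le\theta$ uses a natural slot of $Q_1$ or $Q_2$ that is at most $\theta$. These contribute at most $M(\theta)$, and the sum is $2\theta$.

Let $\theta>A+B$, so that $M(\theta)=2\theta-A-B$. Consider the outcomes that use a natural slot of $Q_1$ or $Q_2$ that is at most $\theta$. Let $a$, $b$, and $b'$ be their masses in type I with $\xi=1$, type II with $\xi=0$, and type II with $\xi=1$, respectively. Then
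\[
a\le A+B,\qquad b'\le b,\qquad a+b+b'\le2\theta-A-B.
\]
Because of the order in which the slots of $Q_0$ were distributed, the event $\beta\le\theta$ has mass
\[
(A+B)+a+\max\{b,\ \theta-A-B\}+b'.
\]
If the maximum is $b$, this is at most $2\theta$. Otherwise it equals $\theta+a+b'$, and $2(a+b')\le a+(a+b+b')\le2\theta$. This proves the claim.

By Lemma~\ref{lem:fill} for a single point, $v$ has a stationary label $g(v)\le2\beta-1$. All three chains have length at least $m$, so Lemma~\ref{lem:extend} finishes this case.

\medskip\noindent\textbf{Case 2: $q<m$.}
We choose slots as follows.
\begin{itemize}
\item If $\xi=1$, choose $n_1$ on $Q_1$ and $n_2$ on $Q_2$.
\item If $\xi=0$ and $t_0>q$, choose $t_0-q\in[1,m-q]$ on both $Q_1$ and $Q_2$.
\item If $\xi=0$ and $t_0\le q$, choose $\sigma:=n_0\in[1,q]$ on $Q_0$. If $\sigma\le q_2$, also choose $m-q+\sigma\le A$ on $Q_1$. Otherwise, also choose $m-q+\sigma-q_2\le B$ on $Q_2$.
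\end{itemize}
Again every slot is chosen with mass at most $1$. Let $\beta$ be the smallest slot chosen on $Q_1$ or $Q_2$, and let $z$ be the midpoint chosen on $Q_0$, if there is one. For points $x$ of $Q_0$, define
\[
\bar g(x):=\min\{\,g(p_0)+d(p_0,x),\ \ d(x,z),\ \ 2\beta-1+d(x,v)\,\}.
\]
We show that $\bar g$ satisfies the hypothesis of Lemma~\ref{lem:fill}. That lemma then labels $Q_0$ with $g(v)\le2\beta-1$, and Lemma~\ref{lem:extend} labels $Q_1$ and $Q_2$.

Fix $x$ and $j<k$. Put $t:=d(p_0,x)\le2q$ and $\theta:=(t+j+1)/2-q\le m$. The third term of $\bar g(x)$ is at most $j$ exactly when $\beta\le\theta$. Imagine $Q_0$ prolonged beyond $v$. When $\xi=0$, call the $t_0$th midpoint from $p_0$ \emph{primary}. It is $z$ if $t_0\le q$, and otherwise it lies at distance $2\beta-1$ beyond $v$.

Let $\mathcal{E}$ be the event that $g(p_0)+t\le j$ or that the primary midpoint is within distance $j$ of $x$. The count in the proof of Lemma~\ref{lem:extend} bounds the mass of $\mathcal{E}$ by $j+1$. That count includes one unit for each of the midpoints numbered $m+1,\dots,q+\theta$ from $p_0$, and these are never primary. So $\mathcal{E}$ has mass at most $j+1-\Delta$, where $\Delta:=(q+\theta-m)_+$.

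It remains to show that the outcomes outside $\mathcal{E}$ with $\beta\le\theta$ have mass at most $\Delta$. Those with $\xi=1$ have mass at most $M(\theta)$. Those with $\xi=0$ must have $t_0\le q$. They also have $\sigma>\theta$, since otherwise $d(x,z)\le j$. Thus $\beta<\sigma$, which forces $\sigma>q_2$. So they satisfy
\[
\max\{\theta,q_2\}<\sigma\le\min\{q,\ \theta+q+q_2-m\},
\]
and their mass is at most $\min\{\Delta,\ q_2,\ m-\theta\}$. Finally,
\[
M(\theta)=\begin{cases}0&\text{if }\theta\le A,\\ \Delta-q_2&\text{if }A<\theta\le B,\\ \Delta-(m-\theta)&\text{if }\theta>B.\end{cases}
\]
In each range the total is at most $\Delta$.
\end{proof}

\section{Counting Lemmas for Contradiction}\label{sec:count}
In this section we use the real lengths $\lambda:=\frac53y$. Thus every vertex of $T$ has depth at most $5/3$, and $\lambda(F)\ge\frac53\cyc(F)$ for every subgraph $F$. Let $H$ be as in Section~\ref{sec:extreme}, and define
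\[
\mathcal{U}:=\sum_{Q\text{ broken}}\lambda(Q)+\sum_{Q\text{ unbroken}}(2\lambda(Q)-1)_+.
\]

\begin{lemma}[Reducibility]\label{lem:reducible}
At least one of the following holds.
\begin{enumerate}
\item[(a)] Some chain of $H$ has length at least $1$.
\item[(b)] The chains at some vertex of degree $3$ have total length at least $2$.
\item[(c)] $\mathcal{U}\ge\cyc(H)$.
\end{enumerate}
\end{lemma}

We assume for the rest of the section that all three fail, and derive a contradiction.

\paragraph{Notation.}
Write $\gamma:=\cyc(H)$. A \emph{piece} is a component of $H$ after its special edges are deleted. Each piece $K$ is a subtree of $T$, and its \emph{top} is its vertex closest to the root. For a vertex $z$, let $h(z):=5/3-\mathrm{depth}(z)$. Every downward path from $z$ has length at most $h(z)$. Let $h(K)$ be the value of $h$ at the top of $K$.

An \emph{arm} is the maximal path of tree edges, possibly trivial, at one end of a broken chain. Each broken chain has two arms. The \emph{deficiency} of an arm of the chain $Q$ is $1-\lambda(Q)>0$. We assign \emph{values} as follows.
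\begin{itemize}
\item An arm of length $a$ and deficiency $q$ has value $a/6-5/12-q/3$.
\item An unbroken chain of length $b$ has value $f(b):=\min\{b,\bar f(b)\}$, where $\bar f(b):=2b/3+1/6$.
\item A piece $K$ with a branch vertex has value $\omega(K)$ equal to $3/2$ plus the values of its arms and unbroken chains.
\item A piece $K$ without a branch vertex lies inside a broken chain, and has value $\omega(K):=\lambda(K)/6$.
\end{itemize}
Observe that $f(b)=b-(2b-1)_+/6$. A broken chain $Q$ contributes $\frac56\lambda(Q)-\frac32$ in total, through its two arms and the pieces inside it. Also, $\gamma-1$ is the number of broken chains minus the number of pieces with a branch vertex. Therefore
\begin{equation}\label{eq:identity}
\sum_K\omega(K)=\lambda(H)-\tfrac16\,\mathcal{U}-\tfrac32(\gamma-1).
\end{equation}

\paragraph{Two key lemmas.} The contradiction comes from the following two bounds.

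\begin{lemma}[Length Surplus]\label{lem:surplus}
We have $\lambda(H)\ge\frac53(\gamma-1)+\sum_Kh(K)$.
\end{lemma}

\begin{lemma}[Value of a Piece]\label{lem:piece}
Every piece $K$ satisfies $\omega(K)\le\frac9{10}h(K)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:reducible}]
Add $9/10$ times the inequality of Lemma~\ref{lem:surplus} to $1/10$ times $\lambda(H)\ge\frac53\gamma$. This gives $\lambda(H)\ge\frac53\gamma-\frac32+\frac9{10}\sum_Kh(K)$. Since $\mathcal{U}<\gamma$, identity \eqref{eq:identity} yields $\sum_K\omega(K)>\frac9{10}\sum_Kh(K)$. This contradicts Lemma~\ref{lem:piece}.
\end{proof}

\subsection{Proof of the Length Surplus Lemma}
\begin{proof}[Proof of Lemma~\ref{lem:surplus}]
Suppose that $H$ has $\mu$ pieces. Then it has $\gamma+\mu-1$ special edges. Let $F$ be the union of $H$ and the paths in $T$ from the tops of the pieces to the root. The tree edges of $F$ form a spanning tree of $F$, so $\cyc(F)=\gamma+\mu-1$. Hence
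\[
\lambda(H)+\sum_K\big(\tfrac53-h(K)\big)\ge\lambda(F)\ge\tfrac53(\gamma+\mu-1).\qedhere
\]
\end{proof}

\subsection{Proof of the Piece Value Lemma}
For $0\le s\le5/3$, define
\[
\varphi(s):=\frac{\min\{s,1\}}6-\frac5{12},\qquad\psi(s):=\max\Big\{\frac s3-\frac23,\ \frac s2-\frac56\Big\}.
\]
The first term of $\psi$ is the larger one for $s\le1$, and the second for $s\ge1$. We have $\varphi\le-1/4$, $\psi\le0$, and
\begin{equation}\label{eq:sum}
\varphi(s)+\psi(s)=s/2-13/12.
\end{equation}
Since (a) fails, an arm of length at most $s$ and deficiency $q$ has value at most $\varphi(s)-q/3$. For a branch vertex $z$, let $Y(z)$ be the total value of the arms and unbroken chains of its piece that lie below $z$. Trivial arms at $z$ count as lying below $z$.

\begin{lemma}\label{lem:planted}
Let $z$ be a branch vertex whose parent edge lies on an unbroken chain of $H$ of length at least $t\ge0$. Suppose that $h:=h(z)+t\le5/3$. Then $f(t)+Y(z)\le\psi(h)$. If $h\le7/6$, then also $\bar f(t)+Y(z)\le\psi(h)$.
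\end{lemma}
\begin{proof}
We use induction from the bottom of the piece. Write $s:=h(z)$ and $Y:=Y(z)$, and note that $t<1$. There are at least two downward branches at $z$. A branch that is an arm has value at most $\varphi(s)$. A branch that starts with an unbroken chain has total value at most $\psi(s)$, by induction. In particular, all branches have non-positive value. Recall that $f\le\bar f$.

\textbf{Case 1.} There are exactly two branches, and both are arms. Since (b) fails, their deficiencies sum to more than $t$. So $Y\le s/3-5/6-t/3$, and $\bar f(t)+Y\le h/3-2/3$.

\textbf{Case 2.} There are exactly two branches: an arm of deficiency $q$, and a branch that starts with an unbroken chain of length $b$. If $t\le1/2$, then \eqref{eq:sum} gives
\[
\bar f(t)+Y\le h/2+t/6-11/12\le h/2-5/6.
\]
If $t>1/2$, then $s\le7/6$. By the second part of the induction hypothesis, the second branch has value at most $\psi(s)-\bar f(b)+f(b)\le\psi(s)-(1/2-b)/3$. Since (b) fails, $q>t+b-1$. So $Y\le s/2-t/3-11/12$, and
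\[
\bar f(t)+Y\le h/2-t/6-3/4\le h/2-5/6.
\]

\textbf{Case 3.} At least two branches start with unbroken chains. Then $Y\le2\psi(s)$. If $s\le1$, then $\bar f(t)+Y\le2h/3-7/6\le h/2-5/6$. If $s\ge1$, then $f(t)+Y\le h-5/3\le h/2-5/6$. If moreover $h\le7/6$, then $\bar f(t)+Y\le h-3/2\le h/2-5/6$.

\textbf{Case 4.} There are at least three branches, and at most one starts with an unbroken chain. By \eqref{eq:sum}, $Y\le2\varphi(s)+\max\{\varphi(s),\psi(s)\}\le s/2-5/4$. So $\bar f(t)+Y\le h/2+t/6-13/12\le h/2-5/6$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:piece}]
Write $h:=h(K)$. If $K$ has no branch vertex, it is a path of length at most $2h$, and $\omega(K)\le h/3$.

Next, suppose that the top of $K$ is an internal vertex of an unbroken chain. Let the ends $z,z'$ of this chain be at distances $t,t'$ below the top. Then
\[
\omega(K)=\tfrac32+f(t+t')+Y(z)+Y(z').
\]
If $h\ge1$, we use $f(t+t')\le f(t)+f(t')$ and Lemma~\ref{lem:planted} to get $\omega(K)\le\frac32+2\psi(h)=h-\frac16\le\frac9{10}h$. If $h\le1$, we use $f(t+t')\le\bar f(t)+\bar f(t')-\frac16$ and the second part of that lemma to get $\omega(K)\le\frac43+2\psi(h)=\frac23h$.

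In the remaining case, $K$ has a highest branch vertex $z$, at some distance $t\ge0$ below the top, and all other branch vertices of $K$ lie below $z$. Put $s:=h(z)=h-t$. There are at least three branches at $z$. All of them go downward, except possibly one arm that passes through the top. This arm has length at most $s+2t$, so its value exceeds the bound for a downward arm by at most $t/3$. It therefore suffices to prove $\omega(K)-t/3\le\frac9{10}s$. There are three cases.
\begin{itemize}
\item Some branch starts with an unbroken chain. Then $\omega(K)-t/3\le\frac32+\psi(s)+2\max\{\varphi(s),\psi(s)\}$. This equals $2s/3$ for $s\le1$, and $\max\{s/2+1/6,\ 3s/2-1\}$ for $1\le s\le5/3$.
\item All branches are arms, and there are at least four. Then $\omega(K)-t/3\le\frac32+4\varphi(s)\le2s/3-1/6$.
\item There are exactly three branches, all of them arms. Since (b) fails, their deficiencies sum to more than $1$. So $\omega(K)-t/3\le\frac32+3\varphi(s)-\frac13\le s/2-1/12$.
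\end{itemize}
Each of these bounds is at most $\frac9{10}s$.
\end{proof}

\section{The Rounding Algorithm}\label{sec:alg}
Let $n:=|E(T)|$ and $\eta:=3\eps/5$. Let $k$ be the least positive even integer with $k\ge2n/\eta$, and set
\[
\ell(e):=\lfloor(1+\eta)k\lambda(e)\rfloor.
\]
We may assume that $\eps\le1$. Every edge set $F$ with $\lambda(F)\ge1$ satisfies $\ell(F)\ge k\lambda(F)$.

\begin{lemma}\label{lem:good}
Every subgraph $H$ of $\Gamma$ has a good labeling.
\end{lemma}
\begin{proof}
We use induction on the number of edges, and then on the number of vertices. A single vertex or a single edge is labeled by Lemma~\ref{lem:extend}. If $H$ is disconnected or has a cut vertex, split it into two smaller graphs that share at most one vertex. Label both, and couple the labelings so that they agree at the shared vertex. If $H$ is a cycle, then it contains a special edge and at least $k$ segments. Choose one of its midpoints uniformly at random, and apply Lemma~\ref{lem:extend} to each maximal path of tree edges.

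Otherwise $H$ is as in Section~\ref{sec:extreme}. If some chain $Q$ has $\ell(Q)\ge k$, apply Lemma~\ref{lem:chains} to $P=\{Q\}$. So suppose that there is no such chain. Then alternative (a) of Lemma~\ref{lem:reducible} fails. If (b) holds, the three chains have total $\ell$-length at least $2k$, and Lemma~\ref{lem:three} applies. If (c) holds, the set $P_0$ of all chains satisfies
\[
u(P_0)\ge(1+\eta)k\,\mathcal{U}-2n\ge k\,\cyc(H)=k\rho(P_0).
\]
Lemma~\ref{lem:chains} then applies to a minimal non-empty subset of $P_0$ with this property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Take a good labeling of $\Gamma$, and let $C$ be the set of tree edges that contain a label $0$. Then $\Gamma-C$ is a forest. By Lemma~\ref{lem:hit}, a subtree $T'$ meets $C$ with probability at most
\[
\diam_\ell(T')/k\le(1+\eta)\tfrac53\,\diam_y(T')=(5/3+\eps)\,\diam_y(T').
\]

We now bound the running time. The induction in Lemma~\ref{lem:good} recurses on edge-disjoint subgraphs, so it makes polynomially many calls. There are $O(nk)$ points. We store each random labeling as an explicit list of outcomes with rational probabilities. Each choice of an event in Lemmas~\ref{lem:fill} and~\ref{lem:three} splits at most one outcome, and the coin $\xi$ doubles their number. At the end of each call, we use Carath\'eodory's theorem to keep polynomially many outcomes while preserving the distribution of the label at each point. Their probabilities form a basic solution of a linear system with a $0/1$ matrix and right-hand side in $\frac1k\mathbb{Z}$, so they have polynomial size.

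A minimal set $P$ for Lemma~\ref{lem:chains} is found by repeatedly minimizing the submodular function $k\rho-u$. Submodular minimization also separates over \eqref{eq:cover}. So a point of $\mathcal{P}_\tau$ can be decomposed into extreme points and rays in polynomial time \cite[Chapter~6]{GLS}. We carry out the process in the proof of Lemma~\ref{lem:chains} for all random choices at once, keeping a weighted list of states. After each round, we reduce this list to a basic solution of the system stating that $\pi$ has its original expectation and that each $w_e$ has expectation at most $1/k$. The listed states are extreme points of the polyhedra $\mathcal{P}_\tau$, so they and their weights have polynomial size. The number of rounds is at most the number of segments plus one. Hence the whole construction is deterministic and takes time polynomial in the input size and $1/\eps$.
\end{proof}

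\section{Conclusion}
We have shown that $\frac12\LP\le\OPT\le\frac53\LP$, and that a solution within a factor $10/3+\eps$ of the optimum can be found in polynomial time. The main open question is whether Theorem~\ref{thm:tree} holds with constant $1$, which would give an essentially optimal ratio for SFVS. Our two reductions need no scaling on broken chains or at vertices of degree three. The loss comes from unbroken chains in Lemma~\ref{lem:chains}, so a version of Lemma~\ref{lem:extreme} that uses their full length is the natural next step. Extending Lemma~\ref{lem:three} from a single vertex to larger subtrees may also lower the constant. Finally, our algorithm relies on the ellipsoid method, and a combinatorial algorithm with the same guarantee would be of interest.

\end{document}
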